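# Homeomorphism and Embedding of Three-Dimensional Simplicial Complexes Are Undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the problems of deciding whether two finite simplicial complexes are homeomorphic, and whether one embeds topologically into the other. Homeomorphism is decidable for two-dimensional complexes and for closed oriented 3-manifolds, and undecidable from dimension four on. Embeddability of a graph into a fixed two-dimensional complex is decidable in polynomial time.

We prove that both problems become undecidable in dimension three. There is a simply connected three-dimensional complex that no algorithm can recognize up to homeomorphism. There is also a fixed three-dimensional complex for which no algorithm can tell which two-dimensional complexes embed into it.

Both results rest on one construction. From any finite presentation of a group, we build a three-dimensional complex in which every trivial word can be undone by a homeomorphism. The homeomorphism pushes a point around a surface and around a branched cover of that surface.

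## 1 Introduction

**Homeomorphism and embedding problems.** Given two finite simplicial complexes, one can ask whether they are homeomorphic, and whether the first one embeds into the second. These are the two basic decision problems of computational topology. We write *$k$-complex* for a finite simplicial complex of dimension at most $k$.

The homeomorphism problem is decidable for 2-complexes, by Whittlesey's classification [23]; Ó Dúnlaing, Watt, and Wilkins [18] showed that it is equivalent to graph isomorphism. Markov [14] proved that it is undecidable for 4-manifolds; see [8] for a recent account and [10] for small unrecognizable examples. In dimension three, the problem is decidable for closed oriented manifolds, as a consequence of geometrization [11]. We have not found an answer for general 3-complexes in the literature.

For embeddings, Colin de Verdière, Magnard, and Mohar [6] considered hosts that are arbitrary complexes. They showed that deciding whether a graph embeds into a 2-complex is NP-complete, and is polynomial for every fixed host. The problem was later shown to be fixed-parameter tractable [5]. One dimension higher, Matoušek, Sedgwick, Tancer, and Wagner [15] gave an algorithm to decide whether a 2-complex embeds into $\mathbb R^3$. The published undecidability results that we know of need a host of dimension at least four: they use Markov's theorem, or concern $\mathbb R^d$ with $d\ge5$, as in [16].

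**Our results.** For a fixed 3-complex $\mathscr C$, we consider the following problems.

> **Homeo$(\mathscr C)$**
> *Input:* A 3-complex $\mathscr X$.
> *Question:* Is $\mathscr X$ homeomorphic to $\mathscr C$?

> **Embed$(\mathscr C)$**
> *Input:* A 2-complex $\mathscr X$.
> *Question:* Does $\mathscr X$ embed topologically into $\mathscr C$?

**Theorem 1.1.** *There is a simply connected 3-complex $\mathscr C$ such that* Homeo$(\mathscr C)$ *is undecidable. This holds even if every triangle of $\mathscr C$ and of the input lies in at most three tetrahedra.*

**Theorem 1.2.** *(a) There is a 3-complex $\mathscr C$ such that* Embed$(\mathscr C)$ *is undecidable.*

*(b) There is a 2-complex $\mathscr N$ such that no algorithm decides whether $\mathscr N$ embeds into an input 3-complex.*

Thus the homeomorphism problem for $k$-complexes is decidable if and only if $k\le2$. Theorem 1.2(a) shows that the polynomial-time algorithm of [6] has no analogue, of any running time, when both dimensions increase by one. Part (b) contrasts with the polynomial-time test for a subdivision of a fixed graph [20].

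**Why do 3-complexes look harder than 3-manifolds and 2-complexes?** An unsolvable word problem is not enough to make homeomorphism undecidable, since 2-complexes already have arbitrary finitely presented fundamental groups. Markov's proof also uses flexibility: in a 4-manifold, homotopic circles are related by a homeomorphism. Curves in 2-complexes and in 3-manifolds are far more rigid.

Our observation is that a little of this flexibility survives in dimension three, provided three sheets may meet along a surface. A curve crossing that surface can be dragged around it, and the two sides can then read the motion in different ways. We arrange that one side sees an arbitrary product of conjugates of relators, while the other side sees a trivial loop.

**Why is dimension three interesting?** It is the threshold dimension, and it is where algorithms for manifolds stop extending to complexes. The failure has the following concrete forms.

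**Corollary 1.3.** *(a) Theorem 1.1 also holds for piecewise linear (PL) homeomorphism. No computable function of the size of a triangulation of $\mathscr C$ bounds the number of stellar moves needed to turn it into a fixed one.*

*(b) Homeomorphism is undecidable even among 3-complexes that are all homotopy equivalent to the same wedge of 2-spheres.*

Our complexes are not manifolds. In particular, we do not settle the problem of embedding into a given 3-manifold; see [2] for recent work on it.

**Strategy of the proof and organization of the paper.** In Section 3, we build a 3-complex $\mathscr Z$ from a group presentation. We draw the relators on a surface and remove their crossings in a branched cover. This combines the overpasses used in [6, Proposition 3.1] with the familiar idea of lifting immersed curves to embedded ones [21]. In Section 4, we show that trivial words are undone by homeomorphisms of $\mathscr Z$. With Markov's scheme, this already gives Theorem 1.1.

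For embeddings there is a further difficulty. Every graph embeds into a book with three pages [6], and our host might likewise contain every 2-complex. In Section 5, we rule this out, using a cover of odd degree and a van Kampen obstruction. In Section 6, we use an excluded 2-complex to pin down the position of the input in the host. Section 7 concludes.

## 2 Preliminaries

### 2.1 Complexes and embeddings

We identify a complex with its underlying space. An *embedding* is an injective continuous map; it need not be PL. Chains and homology have coefficients in $\mathbb Z/2$.

We denote by $\Delta(\ell)$ the 2-skeleton of the simplex with $\ell\ge4$ vertices. Any four of its vertices span an *elementary sphere*. The elementary spheres cover $\Delta(\ell)$, and any two of them are joined by a sequence of elementary spheres in which consecutive ones share a triangle.

A *sphere* in a complex is the image of an embedding of $S^2$.

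**Lemma 2.1.** *Let $U$ be an open subset of a complex, homeomorphic to a connected surface without boundary. Then every sphere that meets $U$ contains $U$.*

*Proof.* The intersection is closed in $U$, and it is open in $U$ by invariance of domain. ∎

### 2.2 Undecidable problems on groups

Fix a finitely presented group $G_0$, with generators $s_1,\dots,s_k$, whose word problem is unsolvable [3]. We write $\varepsilon$ for the empty word and $\langle\!\langle\rho\rangle\!\rangle$ for the normal closure of $\rho$. The next lemma is a form of the Adian–Rabin theorem.

**Lemma 2.2.** *There are a finitely presented group $G$ and, for each word $w$ in $s_1,\dots,s_k$, a word $\rho_w$ computable from $w$, such that:*

- *if $w=1$ in $G_0$, then $\rho_w=\rho_\varepsilon$ in $G$, and $G/\langle\!\langle\rho_w\rangle\!\rangle$ is trivial;*
- *otherwise, $G/\langle\!\langle\rho_w\rangle\!\rangle$ is nontrivial.*

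*Proof.* Let $G$ be obtained from $G_0$ by adding generators $a,b,c$ and the relations
$$a^{-1}ba=c^{-1}b^{-1}cbc,\qquad a^{-2}b^{-1}aba^2=c^{-2}b^{-1}cbc^2,$$
$$a^{-(3+i)}s_iba^{3+i}=c^{-(3+i)}bc^{3+i}\quad(1\le i\le k).$$
Let $\rho_w=a^{-3}[w,b]a^3c^{-3}b^{-1}c^3$. If $w=1$ in $G_0$, then clearly $\rho_w=\rho_\varepsilon$ in $G$. By Miller [17, Lemma 3.6], $G/\langle\!\langle\rho_w\rangle\!\rangle$ is trivial in that case, and contains $G_0$ otherwise. ∎

**Lemma 2.3.** *There is a finite presentation with unsolvable word problem in which every relator is a commutator.*

*Proof.* We use Mihailova's construction [13, Section IV.4]. Let $F$ be the free group on $s_1,\dots,s_k$. Let $M\le F\times F$ be generated by the pairs $(s_i,s_i)$ and the pairs $(r,1)$, where $r$ is a relator of $G_0$. Then $(w,1)\in M$ if and only if $w=1$ in $G_0$. Add to $F\times F$ a generator $t$ that commutes with the generators of $M$. By Britton's lemma, $t$ commutes with $(w,1)$ if and only if $(w,1)\in M$. ∎

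### 2.3 Pushing a point on a surface

Let $F$ be a compact connected surface and $o$ an interior point. An *isotopy* is a path $(h_t)$ of homeomorphisms of $F$, each fixing $\partial F$ pointwise. Its *track* is the path $t\mapsto h_t(o)$. A *push along a loop* $\gamma$ based at $o$ is the last map of an isotopy that starts at the identity and has track $\gamma$.

**Lemma 2.4.** *Every loop in the interior of $F$ based at $o$ admits a push. If $h$ and $h'$ are pushes along homotopic loops, then there is an isotopy from $h$ to $h'$ that fixes $o$ at all times.*

*Proof.* Evaluation at $o$ is a fibration from the group of homeomorphisms fixing $\partial F$ onto the interior of $F$ [7, Section 4.2]. The first claim is path lifting. For the second, go from $h$ back to the identity and then to $h'$. The track of this isotopy is null-homotopic. Lift a null-homotopy, keeping both ends fixed. ∎

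## 3 From a presentation to a 3-complex

Fix a presentation $\langle x_1,\dots,x_m\mid r_1,\dots,r_n\rangle$ of a group $G$, and an integer $q\in\{2,3\}$. All constructions in this section are PL.

Let $B$ be a disk with $m$ holes, $o$ an interior point, and $e$ an arc from $o$ to $\partial B$. We identify $\pi_1(B,o)$ with the free group on $x_1,\dots,x_m$. Each loop based at $o$ then represents an element of $G$.

### 3.1 Removing the crossings of the relators

**Lemma 3.1.** *There exist:*

- *a connected cyclic branched cover $p\colon\tilde B\to B$ of degree $q$, whose branch points lie in the interior of $B$ and not on $e$;*
- *a lift $\tilde e$ of $e$, starting at a point $\tilde o$;*
- *a compact connected subsurface $S\subset\tilde B$ that contains $\tilde e$ and has $\tilde o$ in its interior;*
- *a surface $S^+$, obtained from $S$ by capping with disks $n$ boundary circles disjoint from $\partial\tilde B$;*

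*with the following properties.*

1. *The images under $p$ of the capped circles represent $r_1,\dots,r_n$, up to conjugation and inversion.*
2. *Every loop in $B$ that is based at $o$ and trivial in $G$ is homotopic to $p\circ u$, where $u$ is a loop in the interior of $S$, based at $\tilde o$, that is null-homotopic in $S^+$. Moreover, $p\circ u$ avoids the branch points.*

*Proof.* Consider the graph with one vertex and $m+n$ loops $\alpha_1,\dots,\alpha_m,\beta_1,\dots,\beta_n$. Draw it in general position in the interior of $B$, with its vertex at $o$, so that $\alpha_i$ represents $x_i$ and $\beta_j$ represents $r_j$. We may require that the drawing meets $e$ only at $o$ and has at least one crossing. We may also require that the two ends of each loop are consecutive around $o$, with $e$ not between them.

At each crossing, choose one of the two strands. Place two short slits across this strand, one just before the crossing and one just after it. The slits are pairwise disjoint, avoid $e$, and meet the drawing nowhere else.

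Take $q$ copies of $B$ cut along the slits, indexed by $\mathbb Z/q$. Reglue them so that passing through a slit towards its crossing increases the index by one. This defines $p\colon\tilde B\to B$; the branch points are the endpoints of the slits. Let $\tilde o$ and $\tilde e$ be the copies of $o$ and $e$ on sheet $0$.

Lift the drawing from $\tilde o$. The lift stays on sheet $0$, except that each chosen strand runs on sheet $1$ between its two slits. So all loops lift to closed loops, and the lifted drawing has no crossing. Let $S$ be a regular neighborhood of the union of $\tilde e$ and the lifted drawing.

The group $\pi_1(S,\tilde o)$ is free on the $\alpha_i$ and $\beta_j$. Since $S$ is orientable and the ends of $\beta_j$ are consecutive, one boundary circle of $S$ is parallel to $\beta_j$. Capping these $n$ circles gives $S^+$ and property 1.

For property 2, write the class of the given loop as a product of conjugates of the $r_j^{\pm1}$ by words in the $x_i$. In this product, replace each $r_j$ by $\beta_j$, and each letter $x_i$ of a conjugating word by $\alpha_i$. We obtain a loop $u$ in the lifted drawing, with the required projection. It is null-homotopic in $S^+$ because every $\beta_j$ is. ∎

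### 3.2 The complex and its curves

The complex $\mathscr Z$ consists of three blocks,
$$B\times[-3,0],\qquad \tilde B\times[0,1],\qquad S^+\times[1,2].$$
We call the second coordinate the *level*. At level $0$, we identify each point $(y,0)$ of the second block with the point $(p(y),0)$ of the first. At level $1$, we identify the two copies of $S\times\{1\}$.

The set
$$A=(e\times[-3,0])\cup(\tilde e\times[0,2])$$
is an embedded disk in $\mathscr Z$. Let $c$ be its boundary. One side of $A$ is the vertical arc through $o$ and $\tilde o$. Let $\kappa$ be the rest of $c$. It consists of $e\times\{-3\}$, of $\tilde e\times\{2\}$, and of a vertical arc that lies, at each level, on the boundary of the corresponding surface.

Let $\gamma$ be a PL loop in the interior of $B$, based at $o$ and parameterized by $[-2,-1]$. We define $c_\gamma$ by replacing the arc $\{o\}\times[-2,-1]$ of $c$ with the graph
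$$\{(\gamma(t),t): t\in[-2,-1]\}.$$
This is a simple closed curve, even when $\gamma$ is not simple.

**Proposition 3.2.** *The space $\mathscr Z$ is a 3-complex in which every triangle lies in at least one and at most $q+1$ tetrahedra. The inclusion of $B\times\{0\}$ identifies $\pi_1(\mathscr Z)$ with $G$, and $c_\gamma$ represents the conjugacy class of $\gamma$.*

*Proof.* A triangle at level $0$ lies in one tetrahedron of the first block and in $q$ tetrahedra of the second. Every other triangle lies in one or two.

The first two blocks deformation retract onto $B\times\{0\}$, and the third one onto $S^+\times\{1\}$. So $\mathscr Z$ is homotopy equivalent to $B$ with $n$ disks attached along the images of the capped circles. By Lemma 3.1, its fundamental group is $G$. The last claim holds because $c$ bounds $A$. ∎

## 4 From trivial words to homeomorphisms

The following proposition is the key step.

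**Proposition 4.1.** *If $\gamma$ is trivial in $G$, then there is a homeomorphism $\Phi$ of $\mathscr Z$ such that $\Phi(c)=c_\gamma$. It is the identity on $B\times[-3,-2]$, and on the part of $c$ outside $\{o\}\times(-2,-1)$. In particular, $c_\gamma$ bounds the embedded disk $\Phi(A)$.*

*Proof.* Let $u$ be the loop given by Lemma 3.1 for $\gamma$. We first define three pushes.

Remove from $B$ small open disks around the branch points, disjoint from $p\circ u$. In the resulting surface, choose an isotopy $(h_t)$ that starts at the identity and has track $p\circ u$. Extend it by the identity to $B$, and let $h$ be its last map.

Since $(h_t)$ is the identity on $\partial B$ and near the branch points, it lifts to an isotopy of $\tilde B$ that starts at the identity. The track of $\tilde o$ under the lift is $u$. So the last map $\tilde h$ is a push along $u$ in $\tilde B$, and $p\circ\tilde h=h\circ p$.

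Finally, let $k$ be a push along $u$ in $S$. Extended by the identity, it is also a push along $u$ in $\tilde B$ and in $S^+$.

We now define $\Phi$ level by level, by an isotopy on each interval.

1. On levels $[-3,-2]$, we use the identity of $B$.
2. On levels $[-2,-1]$, we use an isotopy of $B$ that starts at the identity and has track $\gamma$. Let $h'$ be its last map.
3. On levels $[-1,0]$, we use an isotopy of $B$ from $h'$ to $h$ that fixes $o$. It exists by Lemma 2.4, because $\gamma$ and $p\circ u$ are homotopic in $B$. This isotopy may move the branch points at intermediate levels, which is harmless.
4. On levels $[0,1]$, we use an isotopy of $\tilde B$ from $\tilde h$ to $k$ that fixes $\tilde o$. It exists because both maps are pushes along $u$.
5. On levels $[1,2]$, we use an isotopy of $S^+$ from $k$ to the identity that fixes $\tilde o$. It exists because $u$ is null-homotopic in $S^+$.

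These maps respect the identifications at level $0$, since $p\circ\tilde h=h\circ p$. They respect those at level $1$, since both sides preserve $S$ and restrict to $k$ there. So they define a continuous bijection $\Phi$ of the compact space $\mathscr Z$, hence a homeomorphism.

The map $\Phi$ fixes $\kappa$, because it is the identity at levels $-3$ and $2$, and all the isotopies fix the boundaries. It sends $\{o\}\times[-2,-1]$ to the graph of $\gamma$, and it fixes the rest of the vertical arc through $o$ and $\tilde o$. ∎

## 5 A 2-complex that does not embed

In this section and the next, we take $q=3$ and the presentation of Lemma 2.3. We first enlarge $\mathscr Z$ slightly.

Let $\Gamma$ be a simple graph embedded in the interior of $B$ as a deformation retract, having $o$ as a vertex and no nontrivial automorphism. For instance, subdivide a wedge of $m$ circles, and attach paths of pairwise distinct lengths to all its vertices. Let $T$ be a triangle, with one side identified with $[-2,-1]$ and opposite vertex $v$.

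We obtain $\mathscr Z'$ by gluing $\Gamma\times T$ to $\mathscr Z$ along $\Gamma\times[-2,-1]$.

Let $\lambda$ be the simple closed curve obtained from $c$ by replacing the side $\{o\}\times[-2,-1]$ of $\{o\}\times T$ with its two other sides. We obtain $\mathscr Z''$ by attaching a disk $E$ to $\mathscr Z'$ along $\lambda$. Since $\lambda$ is null-homotopic in $\mathscr Z'$, we still have $\pi_1(\mathscr Z'')=G$.

**Proposition 5.1.** *For $\ell$ large enough, $\Delta(\ell)$ does not embed into $\mathscr Z''$.*

The proof uses two lemmas. The first one moves the problem into a 4-manifold.

**Lemma 5.2.** *The complex $\mathscr Z'$ is the quotient, by a PL action of $\mathbb Z/3$, of a polyhedron $\tilde{\mathscr Z}$ contained in the interior of a compact connected PL 4-manifold $W$.*

The action need not extend to $W$.

*Proof.* Let $g$ generate the deck group of $p$. Let $U_0,U_1,U_2$ be three copies of the union of the blocks $\tilde B\times[0,1]$ and $S^+\times[1,2]$, glued at level $1$ as before. To form $\tilde{\mathscr Z}$, start with
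$$(\tilde B\times[-3,0])\cup(p^{-1}(\Gamma)\times T),$$
and identify each point $(y,0)$ of $U_i$ with $(g^iy,0)$. The group $\mathbb Z/3$ acts by $g$ on the displayed part and permutes the $U_i$ cyclically. The quotient is $\mathscr Z'$.

In the interior of a disk $D$, draw the segment $[-3,0]$ with the triangle $T$ attached to it. Add three arcs from the point $0$ to $\partial D$, disjoint from the rest of the picture and from each other except at $0$. Then $\tilde B\times D$ contains the displayed part. It also contains the block $\tilde B\times[0,1]$ of $U_i$, placed over the $i$th arc by means of $g^i$.

For each $i$, let $I_i\subset\partial D$ be a short interval around the end of the $i$th arc. Let $D_i$ be a new disk whose boundary contains $I_i$. Glue $S^+\times D_i$ to $\tilde B\times D$ by identifying $S\times I_i$ with $g^i(S)\times I_i$. We are gluing along three-dimensional submanifolds of the boundaries, so the result is a 4-manifold. Prolonging the $i$th arc into $D_i$ gives room for the block $S^+\times[1,2]$ of $U_i$. Adding a collar gives $W$. ∎

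The second lemma is a van Kampen–Flores statement for chain maps, in the spirit of [1, 9, 19]. We include a proof of the form that we need. We call a chain map *odd* if it sends every vertex to an odd number of points.

**Lemma 5.3.** *Let $W$ be a compact connected PL 4-manifold, let $b=\dim H_2(W)$, and let $K$ be the disjoint union of $b+1$ copies of $\Delta(7)$. There is no odd chain map $\theta$ from the simplicial chains of $K$ to the PL chains of the interior of $W$ that sends disjoint simplices to chains with disjoint supports.*

*Proof.* Recall that two 2-chains $x,y$ in $W$ have an intersection number $x\cdot y\in\mathbb Z/2$ whenever each avoids the boundary of the other. For cycles, it depends only on the homology classes.

Consider first one copy $J$ of $\Delta(7)$. We call a chain map on $J$ *generic* if disjoint simplices whose dimensions sum to at most three have images with disjoint supports. For such a map, set
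$$\nu(\theta)=\sum\theta(\sigma)\cdot\theta(\tau),$$
where the sum is over unordered pairs of disjoint triangles.

An *elementary change* is given by a simplex $\alpha$ and a chain $y$ of dimension $\dim\alpha+1$. It adds $\partial y$ to $\theta(\alpha)$, and adds $y$ to $\theta(\beta)$ for every simplex $\beta$ having $\alpha$ as a facet. An elementary change between generic maps preserves $\nu$:

- If $\alpha$ is a vertex, the images of the triangles do not change.
- If $\alpha$ is an edge, then each triangle $\tau$ disjoint from $\alpha$ is disjoint from exactly two triangles containing $\alpha$. So the term $y\cdot\theta(\tau)$ is added twice.
- If $\alpha$ is a triangle, then the triangles disjoint from $\alpha$ form a cycle $z$, and $\nu$ changes by $\partial y\cdot\theta(z)=0$.

Now suppose that $\theta$ is as in the statement, so that $\nu(\theta)=0$ on $J$. Let $\theta_0$ be induced by a general position linear map of $J$ into a small ball of $W$, away from the supports of $\theta$. By van Kampen's theorem [22], $\nu(\theta_0)=1$.

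Fix a vertex $v_0$ of $J$. For each triangle $\sigma$ not containing $v_0$, consider the elementary sphere spanned by $v_0$ and $\sigma$. These spheres form a basis of $H_2(J)$. Let $z_\sigma$ be a small general position perturbation of the image of this sphere under $\theta$. Let $\theta_1$ be obtained from $\theta_0$ by adding $z_\sigma$ to $\theta_0(\sigma)$ for each such $\sigma$.

The maps $\theta|_J$ and $\theta_1$ agree on $H_2(J)$ by construction. They agree on $H_0(J)$ because both are odd, and $H_1(J)=0$. As the coefficients form a field, the two maps are chain homotopic. Put the chain homotopy in general position, and apply it one simplex at a time, by increasing dimension. This is a sequence of elementary changes between generic maps. Hence
$$0=\nu(\theta)=\nu(\theta_1)=1+\sum z_\sigma\cdot z_\tau,$$
where the sum is over unordered pairs of disjoint triangles not containing $v_0$. So the intersection form is nonzero on $\theta_*H_2(J)$.

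We thus obtain, from the $i$th copy of $\Delta(7)$, classes $y_i,y_i'$ with $y_i\cdot y'_i=1$. Different copies have disjoint supports, so $y_i\cdot y_j'=0$ for $i\ne j$. The $b+1$ classes $y_i$ are then linearly independent in $H_2(W)$, a contradiction. ∎

*Proof of Proposition 5.1.* Let $W$ be as in Lemma 5.2, let $b=\dim H_2(W)$, and let $\ell\ge7(b+2)$. Suppose that $\Delta(\ell)$ embeds into $\mathscr Z''$. Then $\mathscr Z''$ contains $b+2$ disjoint copies of $\Delta(7)$. By Lemma 2.1, a copy that meets the interior of $E$ contains it, so at most one copy does. Hence the complex $K$ of Lemma 5.3 embeds into $\mathscr Z'$.

Triangulate $\tilde{\mathscr Z}$ finely, in such a way that the action is simplicial and the orbits of simplices triangulate $\mathscr Z'$. Take a simplicial approximation of the embedding, defined on a subdivision of $K$. If the triangulation is fine enough, disjoint simplices of $K$ still have disjoint images. This gives a chain map from $K$ to $\mathscr Z'$.

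Compose it with the transfer, which sends a simplex of $\mathscr Z'$ to the sum of the three translates of any of its lifts. The transfer is a chain map and preserves disjointness of supports. It is odd because three is odd. The composition contradicts Lemma 5.3. ∎

## 6 Reduction to embeddability into a fixed 3-complex

Let $\mathscr N=\Delta(\ell)$, where $\ell\ge7$ satisfies Proposition 5.1 and is at least the number of vertices of $\Gamma$. We regard $\Gamma$ as a subgraph of the 1-skeleton of $\mathscr N$. The host $\mathscr H$ is obtained by gluing $\mathscr N$ to $\mathscr Z''$, identifying this subgraph with $\Gamma\times\{v\}$. Thus $\mathscr N\cap\mathscr Z''=\Gamma$.

Let $\gamma$ be a closed walk in $\Gamma$, based at $o$, that uses every edge. We denote by $\mathscr N_\gamma$ the 2-complex obtained from $\mathscr N$ by attaching a disk along $\gamma$.

**Proposition 6.1.** *The complex $\mathscr N_\gamma$ embeds into $\mathscr H$ if and only if $\gamma$ is trivial in $G$.*

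We first construct the embedding, and then show that $\mathscr N$ has only one place to go.

**Lemma 6.2.** *If $\gamma$ is trivial in $G$, then $\mathscr N_\gamma$ embeds into $\mathscr H$.*

*Proof.* Map $\mathscr N$ by the identity. We assemble the attached disk from three pieces.

Parameterize $\gamma$ by $[-2,-1]$. The first piece is the disk $\Phi(A)\subset\mathscr Z$ of Proposition 4.1, bounded by $c_\gamma$.

The second piece is the rectangle $[-2,-1]\times[0,1]$, mapped to $\Gamma\times T$ by
$$(t,s)\mapsto\bigl(\gamma(t),\,(1-s)t+sv\bigr).$$
This map is injective for $s<1$. Its image meets $\mathscr Z$ only for $s=0$, along the graph of $\gamma$, which is an arc of $c_\gamma$. Its side $s=1$ follows $\gamma$ in $\Gamma\times\{v\}$.

Together, these two pieces form a disk whose boundary follows $\gamma$ and then $\lambda$. The third piece is $E$, which fills in $\lambda$. We obtain a map of a disk to $\mathscr Z''$ whose boundary follows $\gamma$, and whose interior is mapped injectively into $\mathscr Z''\setminus\Gamma$. ∎

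**Lemma 6.3.** *Every embedding $f\colon\mathscr N\to\mathscr H$ is a homeomorphism onto $\mathscr N$. It sends vertices to vertices and edges to edges.*

*Proof.* We first claim that *every sphere $\Sigma$ in $\mathscr H$ either lies in $\mathscr Z''$ or is a union of triangles of $\mathscr N$*.

By Lemma 2.1, $\Sigma$ contains each triangle of $\mathscr N$ whose interior it meets. Let $z$ be the sum of these triangles. Comparing local homology groups at an interior point of each triangle shows that $z$ is the image of the fundamental class of $\Sigma$ in
$$H_2(\mathscr H,\mathscr Z'')\cong H_2(\mathscr N,\Gamma).$$
By the exact sequence of the pair, $\partial z$ is a cycle of $\Gamma$ that is null-homologous in $\mathscr Z''$. Since all relators are commutators, the map $H_1(\Gamma)\to H_1(\mathscr Z'')$ is an isomorphism. So $\partial z=0$.

If $z\ne0$, then its support is a polyhedron in $\Sigma$ with nonzero second homology, and by Alexander duality it is all of $\Sigma$. If $z=0$, then $\Sigma\setminus\mathscr Z''$ is an open subset of $\Sigma$ contained in a graph, so it is empty. This proves the claim.

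Apply the claim to the images of the elementary spheres of $\mathscr N$. If two of them share a triangle, then they are of the same kind, because the image of a triangle cannot lie in $\Gamma$. So all of them are of the same kind. By Proposition 5.1, they do not all lie in $\mathscr Z''$. Hence $f(\mathscr N)$ is a subcomplex of $\mathscr N$.

Every triangle of $\mathscr N$ lies in a 2-cycle, so a subcomplex missing a triangle has a smaller second Betti number. Therefore $f(\mathscr N)=\mathscr N$. Finally, the 1-skeleton is the set of points where $\mathscr N$ is not locally a surface, and the vertices are the branch points of the 1-skeleton. So $f$ preserves both. ∎

*Proof of Proposition 6.1.* One direction is Lemma 6.2. Conversely, let $f\colon\mathscr N_\gamma\to\mathscr H$ be an embedding. By Lemma 6.3, $f(\mathscr N)=\mathscr N$. So the interior of the attached disk is mapped into $\mathscr H\setminus\mathscr N$, and the closed disk is mapped into $\mathscr Z''$.

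As $\gamma$ uses every edge, it follows that $f(\Gamma)\subset\mathscr N\cap\mathscr Z''=\Gamma$. Thus $f$ induces an automorphism of $\Gamma$, which must be trivial. Hence $f\circ\gamma$ is homotopic to $\gamma$ in $\Gamma$. It is also null-homotopic in $\mathscr Z''$, so $\gamma$ is trivial in $G$. ∎

## 7 Proof of Theorems 1.1 and 1.2

*Proof of Theorem 1.1.* Build $\mathscr Z$ with $q=2$, from the group $G$ of Lemma 2.2. Fix a PL loop $\delta$ in the interior of $B$, parameterized by $[-3,-2]$, that represents $\rho_\varepsilon$.

Given a word $w$, compute a PL loop $\gamma_w$ representing $\rho_\varepsilon^{-1}\rho_w$; for $w=\varepsilon$, take the constant loop. Let $d_w$ be obtained from $c_{\gamma_w}$ by replacing $\{o\}\times[-3,-2]$ with the graph of $\delta$. This is a simple closed curve, and it represents the conjugacy class of $\rho_w$.

Subdivide $\mathscr Z$ so that $d_w$ is a subcomplex, and add the join of $d_w$ with a new edge. This attaches a 3-ball along its equator. The resulting 3-complex $\mathscr X_w$ is computable from $w$. By Proposition 3.2, each of its triangles lies in at most three tetrahedra, and
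$$\pi_1(\mathscr X_w)\cong G/\langle\!\langle\rho_w\rangle\!\rangle.$$
Let $\mathscr C=\mathscr X_\varepsilon$, which is simply connected.

If $w\neq1$ in $G_0$, then $\mathscr X_w$ is not simply connected, so it is not homeomorphic to $\mathscr C$.

If $w=1$ in $G_0$, then $\gamma_w$ is trivial in $G$. The homeomorphism $\Phi$ of Proposition 4.1 is the identity on levels $[-3,-2]$, so it sends $d_\varepsilon$ to $d_w$. A homeomorphism between equators extends to the balls. Hence $\mathscr X_w$ is homeomorphic to $\mathscr C$.

An algorithm for Homeo$(\mathscr C)$ would therefore solve the word problem of $G_0$. ∎

*Proof of Theorem 1.2.* We use the notation of Sections 5 and 6. Given a word in the generators of $G$, compute a closed walk in $\Gamma$ that represents it. Append a closed walk through all the edges, followed by its reversal, and call the result $\gamma$.

(a) A triangulation of $\mathscr N_\gamma$ is computable from $\gamma$. By Proposition 6.1 and Lemma 2.3, Embed$(\mathscr H)$ is undecidable.

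(b) From the interior of each triangle $\sigma$ of $\mathscr N$, remove a small open disk. Glue a copy $\mathscr Z_\sigma$ of $\mathscr Z$ to the resulting hole, identifying its boundary with $c_\gamma$. This gives a 3-complex $\mathscr Y_\gamma$, computable from $\gamma$. Let $\sigma^\circ$ be the open annulus between $\partial\sigma$ and the hole. We show that $\mathscr N$ embeds into $\mathscr Y_\gamma$ if and only if $\gamma$ is trivial in $G$.

If $\gamma$ is trivial, the disks given by Proposition 4.1 fill the holes.

Conversely, suppose that $\mathscr N$ embeds. The complement of the annuli $\sigma^\circ$ is the disjoint union of a graph and the copies of $\mathscr Z$. By Proposition 5.1, it cannot contain the image of $\mathscr N$. So the image $\Sigma$ of some elementary sphere meets some $\sigma^\circ$. By Lemma 2.1, $\Sigma$ contains $\sigma^\circ$, and hence the curve $c_\gamma\subset\mathscr Z_\sigma$.

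This curve cuts $\Sigma$ into two open disks, one of which contains $\sigma^\circ$. The other one is connected, avoids $\sigma^\circ$, and accumulates on $c_\gamma$. Since $\sigma^\circ$ separates $\mathscr Z_\sigma$ from the rest of $\mathscr Y_\gamma$, this disk lies in $\mathscr Z_\sigma$. So $c_\gamma$ is null-homotopic in $\mathscr Z$, and $\gamma$ is trivial in $G$. ∎

*Proof of Corollary 1.3.* (a) Homeomorphic 3-complexes are PL homeomorphic, by a theorem of Brown [4]. This gives the first claim. PL homeomorphic complexes are related by finitely many stellar subdivisions and their inverses [12]. A computable bound on their number would decide Homeo$(\mathscr C)$ by exhaustive search.

(b) Let $\mathscr X_w^+$ be obtained from $\mathscr X_w$ by attaching a disk along each of the $m$ holes of $B\times\{-3\}$. This complex is simply connected. It is homotopy equivalent to a 2-complex whose Euler characteristic does not depend on $w$, hence to a fixed wedge of 2-spheres.

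If $w=1$ in $G_0$, the homeomorphism constructed above is the identity at level $-3$, so it extends over the new disks. Conversely, $\mathscr X_w$ is the closure of the set of points of $\mathscr X_w^+$ that have a neighborhood homeomorphic to $\mathbb R^3$. So a homeomorphism $\mathscr X_w^+\to\mathscr X_\varepsilon^+$ restricts to a homeomorphism $\mathscr X_w\to\mathscr X_\varepsilon$, and then $w=1$ in $G_0$. ∎
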